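\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\cZ{\mathcal{Z}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cX{\mathcal{X}}
\def\eps{\varepsilon}
\def\1{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{\textbf{Local collisions and convergence rate of particle systems
to the spatially inhomogeneous Landau--Coulomb equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the spatially inhomogeneous Landau equation with Coulomb potential,
with or without a self-consistent Poisson field, from a system of $N$ moving
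particles undergoing diffusive binary collisions. The collisions are either of
Kac's conservative type or of the type studied by Fontbona, Gu\'erin and
M\'el\'eard. They take place within a distance $\eps$, and the Coulomb kernel is
truncated at relative speeds below $r$. Both scales vanish with $N$, and all
power laws for which $N\eps^3r^3\to\infty$ are allowed. No noise is added to the
dynamics and the collision rate is not capped in dense regions. As long as the
limit equation has a regular solution without vacuum, we show that all $N$
trajectories stay close to independent copies of the nonlinear process, at the
rate $\eps^2+r^2+(N\eps^3r^3)^{-1/2}$ up to an arbitrarily small power of $N$.
The main difficulty is to rule out clusters and voids at the scale of the
collisions. We do this by showing that velocity averaging turns the feedback of
the fluctuations on the diffusion coefficients into a contraction in $L^p$, for
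every finite $p\geq2$.
\end{abstract}

\section{Introduction and main statements}

Let $\TT=\RR^3/\mathbb{Z}^3$ and $\cZ=\TT\times\RR^3$. We are interested in the
nonlinear diffusion process $\bar Z=(\bar X,\bar V)$ in $\cZ$ given by
\begin{equation}\label{eq:nonlin}
d\bar X_t=\bar V_t\,dt,\qquad
d\bar V_t=\bar B(t,\bar Z_t)\,dt+\big(2\bar A(t,\bar Z_t)\big)^{1/2}dW_t,
\end{equation}
whose coefficients depend on the density $f_t$ of $\bar Z_t$ through
$$\bar A=a*_vf,\qquad \bar B=2\,b*_vf+q\,K*_x\rho,\qquad \rho=\int f\,dv .$$
Here
$$a(w)=\frac1{|w|}\Big(I-\frac{w\otimes w}{|w|^2}\Big),\qquad
b(w)=\nabla\cdot a(w)=-\frac{2w}{|w|^3},$$
$q$ is a real constant, and $K=-\nabla G$ with $-\Delta G=\delta_0-1$ on $\TT$.
The forward equation of \eqref{eq:nonlin} is
\begin{equation}\label{eq:VPL}
\partial_tf+v\cdot\nabla_xf+q(K*\rho)\cdot\nabla_vf
=\nabla_v\cdot\int_{\RR^3} a(v-v_*)\big[f_*\nabla_vf-f\,\nabla_{v_*}f_*\big]dv_*,
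\end{equation}
with $f_*=f(t,x,v_*)$. For $q=0$ this is the Landau equation with Coulomb
potential. For $q>0$ it is the Vlasov--Poisson--Landau system, the basic kinetic
model of a collisional plasma.

\smallskip

Our purpose is to obtain \eqref{eq:nonlin} and \eqref{eq:VPL} from a simulable
particle system, at an explicit pathwise rate. Collisions in \eqref{eq:VPL} are
local in space, so the range of the interaction must shrink as the number of
particles grows. Fix an even smooth probability density $\chi$ supported in the
unit ball of $\RR^3$, and a smooth nondecreasing function $\omega$ equal to $0$
on $[0,1]$ and to $1$ on $[2,\infty)$. For $\eps,r\in(0,1)$ put
$$\chi_\eps=\eps^{-3}\chi(\cdot/\eps),\qquad a_r(w)=\omega(|w|/r)\,a(w),\qquad
b_r(w)=\nabla\cdot a_r(w)=\omega(|w|/r)\,b(w).$$
Functions of $x$ are periodized when needed. For a finite signed measure $m$ on
$\cZ$ and $z=(x,v)$, let
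\begin{align*}
A[m](z)&=\int\chi_\eps(x-x')\,a_r(v-v')\,m(dz'),\\
B[m](z)&=\int\big(2\chi_\eps(x-x')\,b_r(v-v')+q\,(K*\chi_\eps)(x-x')\big)\,m(dz').
\end{align*}
The particles $Z^i=(X^i,V^i)$, $1\leq i\leq N$, start independently with law
$f_0$. With $\mu_t=\frac1N\sum_i\delta_{Z^i_t}$, they solve
\begin{equation}\label{eq:particles}
\begin{split}
dX^i_t&=V^i_t\,dt,\\
dV^i_t&=B[\mu_t](Z^i_t)\,dt+\sqrt{\frac2N}\sum_{j\neq i}
\Big(\chi_\eps(X^i_t-X^j_t)\,a_r(V^i_t-V^j_t)\Big)^{1/2}dW^{ij}_t .
\end{split}
\end{equation}
We treat two choices of the Brownian motions at once. In the first, all the
$W^{ij}$ are independent, as in Fontbona, Gu\'erin and M\'el\'eard \cite{FGM}.
In the second, the $W^{ij}$ with $i<j$ are independent and $W^{ji}=-W^{ij}$.
This is Kac's model for grazing collisions \cite{MPS,Car}, and it conserves
momentum and total energy pathwise. In both cases \eqref{eq:particles} has
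Lipschitz coefficients for fixed $N$. Colliding nearby particles in pairs is
also the principle of the Monte Carlo methods used for plasmas since Takizuka
and Abe \cite{TA}.

\smallskip

Convergence of such systems has been studied in the spatially homogeneous case,
where the nonlinear process goes back to Funaki \cite{Fun}. The first rate was
obtained in \cite{FGM} for Lipschitz coefficients, which includes Maxwell
molecules, and it was improved by Fournier \cite{Fou}. The conservative system
was treated by Carrapatoso \cite{Car} for Maxwell molecules and by Fournier and
Guillin \cite{FG} for hard potentials. Fournier and Hauray \cite{FH} reached
moderately soft potentials. The Coulomb case was settled by Feng and Wang
\cite{FW1} and by Tabary \cite{Tab}, and a rate has just been given in
\cite{FW2}.

With a space variable, the formal limit of \eqref{eq:particles} at fixed $\eps$
is the delocalized, or fuzzy, Landau equation (see Duong and He \cite{DH}).
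For the Boltzmann equation with cutoff, a stochastic model with local collisions
was treated by Rezakhanlou \cite{Rez}, by compactness. We know of no earlier
proof, even without a rate, that a system of the form \eqref{eq:particles}
converges to \eqref{eq:VPL}.

The obstacle is that each particle feels only about $N\eps^3$ neighbors, and
nothing prevents a priori these neighborhoods from becoming overcrowded or
empty. The Lipschitz constants of $A[\mu_t]$ and $B[\mu_t]$ are a priori powers
of $N$, so a direct coupling loses an exponential factor. Entropy bounds control
$\rho\log\rho$, whereas the collision term is quadratic in $\rho$. Finally, in
contrast with the moderately interacting diffusions of Oelschl\"ager
\cite{Oel}, there is no independent noise to rely on. All the diffusion is
produced by the fluctuating coefficient that we want to estimate.

\medskip

We fix $T>0$ and make the following assumption on the limit.

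\medskip\noindent
{\bf (H)} {\it $f$ is a classical solution of \eqref{eq:VPL} on $[0,T]$, each
$f_t$ is a probability density, and $\rho>0$ on $[0,T]\times\TT$. The
derivatives of $f$ in $z$ of order at most $5$ are continuous and bounded by
$C_k\br{v}^{-k}$ for every $k$, where $\br v=(1+|v|^2)^{1/2}$.}

\medskip\noindent
No smallness is required, nor any bound on $\log f$. For $q=0$, the solutions of
Henderson, Snelson and Tarfulea \cite{HST} satisfy (H) on some time interval,
for all smooth data with positive spatial density whose derivatives have
Gaussian decay. Global regular solutions near a Maxwellian are constructed in
\cite{Guo1} for $q=0$ and in \cite{Guo2,CLN} for $q>0$.

The scales $\eps$ and $r$ depend on $N$. We only ask that, for some fixed
$\alpha>0$,
\begin{equation}\label{eq:delta}
\delta:=\eps^2+r^2+(N\eps^3r^3)^{-1/2}\leq N^{-\alpha}.
\end{equation}
Here is the main result.

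\begin{theo}\label{main}
Assume (H) and \eqref{eq:delta}. On an extension of the probability space of
\eqref{eq:particles} there exist independent copies $\bar Z^1,\dots,\bar Z^N$ of
the nonlinear process \eqref{eq:nonlin}, with $\bar Z^i_0=Z^i_0$, such that for
all $\kappa,D>0$,
$$\PP\Big(\max_{i\leq N}\sup_{t\leq T}|Z^i_t-\bar Z^i_t|>N^\kappa\delta\Big)
\leq CN^{-D},\qquad
\EE\Big(\max_{i\leq N}\sup_{t\leq T}|Z^i_t-\bar Z^i_t|^2\Big)\leq CN^{\kappa}\delta^2 .$$
The constant $C$ does not depend on $N$, $\eps$ or $r$.
\end{theo}

Every range $\eps=N^{-\beta}$ with $0<\beta<1/3$ is admissible. This covers all
power laws above the typical distance $N^{-1/3}$ between particles. The choice
$\eps=r=N^{-1/10}$ gives the rate $N^{-1/5+\kappa}$ (see Corollary
\ref{coro:rate}).

\smallskip

Theorem \ref{main} follows from a law of large numbers at the scale of the
collisions, valid simultaneously at all times and all points. Let
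$$f^N_t(x,v)=\frac1N\sum_{i=1}^N\chi_\eps(x-X^i_t)\,\chi_r(v-V^i_t).$$

\begin{theo}\label{theo:local}
Assume (H) and \eqref{eq:delta}, and let $\kappa,D>0$. With probability at least
$1-CN^{-D}$ we have $\max_i\sup_{t\leq T}|V^i_t|<N^\kappa$ and
$$\sup_{[0,T]\times\cZ}\Big(|f^N-f|+|A[\mu]-\bar A|+|B[\mu]-\bar B|\Big)<N^\kappa\delta .$$
\end{theo}

Notice that $\delta$ is the usual bias plus standard deviation of the estimator
$f^N_t$ for an independent sample of $f_t$. The interaction costs only the
factor $N^\kappa$.

\smallskip

The idea of the proof is as follows. As long as the empirical coefficients are
close to their limits, we compare the particles with a linear hypoelliptic
diffusion, in the spirit of the perturbation argument of Stroock and Varadhan
\cite[Chapter 7]{SV}. This bounds the local fluctuation of $\mu_t$ by the
fluctuation of the coefficients. The constant is not small, even for short
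times, because the response takes place in a time of order $\eps^{2/3}$.
However, the coefficients are velocity averages of $\mu_t$. By the averaging
effect of Golse, Lions, Perthame and Sentis \cite{GLPS}, their high spatial
frequencies are much smaller than those of $\mu_t$. This gain is absent in
$L^\infty$, but it is present in each $L^p$ with $2\leq p<\infty$. The low
frequencies are controlled by the linearized equation. We thus close the estimate
in $L^p$, at a rate that does not deteriorate with $p$, and then take $p$ large
to recover a uniform bound.

\medskip

The paper proceeds as follows. Section 2 contains the deterministic tools. In
Section 3 we stop the particle system and show that the stopped system does not
form clusters. Section 4 bounds the fluctuation of the empirical measure in terms
of that of the coefficients. In Section 5 we prove the converse bound with a
gain, and deduce Theorem \ref{theo:local}. Section 6 contains the coupling, the
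proof of Theorem \ref{main} and the explicit rates.

\section{The linear kinetic equation and velocity averages}

Until the end of Section 5 we fix an exponent $p\geq2$, then a small number
$\eta>0$, and we set
$$R=N^\eta .$$
The smallness of $\eta$ depends only on $p$, $\alpha$ and $\kappa$. Constants
$C,c$ may depend on $f,T,q,\chi,\omega,\alpha,p,\eta$ and on the order of the
moments or derivatives under consideration, but never on $N,\eps,r$. We write
$$U\lesssim U'\quad\mbox{ if }\quad U\leq CR^{C_0}U'\mbox{ for an {\it absolute} constant }C_0 .$$
In particular $\log N\lesssim1$. We may assume that $N$ is large. By
\eqref{eq:delta}, $\delta\geq N^{-1/2}$, $(\eps r)^{-3}\leq N\delta^2$ and
$\eps,r\leq N^{-\alpha/2}$. A term of size $O(N^{-10})$ is called
{\it negligible}. We write $\cZ_L=\TT\times\{|v|\leq L\}$, and $\|\cdot\|_n$ for
the norm of $L^n(\Omega)$.

The limit diffusion degenerates at large velocities, so we modify it there. With
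$\omega_R=\omega(|v|/R)$, let
$$A^\sharp=(1-\omega_R)A[f_t]+\omega_RI,\qquad B^\sharp=(1-\omega_R)B[f_t],\qquad
L=v\cdot\nabla_x+A^\sharp:\nabla_v^2+B^\sharp\cdot\nabla_v .$$

\begin{lem}\label{lem:coef}
The functions $\bar A,\bar B,A^\sharp,B^\sharp$, their derivatives in $z$ of
order at most $3$ and their first time derivatives are bounded by $C$. Moreover,
$$\bar A\geq c\br v^{-3}I,\qquad A^\sharp\geq cR^{-3}I,\qquad
|A[f]-\bar A|+|B[f]-\bar B|\leq C\delta,$$
and $\partial_tf=L^*f+e$ with $|e|\leq C\delta\br v^{-4}$.
\end{lem}

\begin{proof}
The upper bounds follow by putting the derivatives on $f$, since $K$ is
integrable and $a,b$ are locally integrable and bounded at infinity. The kernel
$\chi$ is even, $\int|a-a_r|\leq Cr^2$, and $b-b_r$ is odd with
$\int|w||b-b_r|\leq Cr^2$. Hence $A[f]-\bar A$, $B[f]-\bar B$ and their
derivatives in $z$ of order at most $2$ are $O(\eps^2+r^2)$. Since
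$$e=\nabla_v^2:\big((\bar A-A^\sharp)f\big)-\nabla_v\cdot\big((\bar B-B^\sharp)f\big),$$
this gives the bound on $e$ for $|v|\leq R$. For $|v|\geq R$ it follows from the
decay of $f$.

By (H) and compactness, there is $c>0$ such that each $f(t,x,\cdot)$ is at least
$c$ on some ball of radius $c$ contained in $\{|v|\leq1/c\}$. For a unit vector
$\xi$ we have
$\xi\cdot a(v-v')\xi=\mathrm{dist}(v',v+\RR\xi)^2\,|v-v'|^{-3}$. Integrating over
that ball gives the lower bound on $\bar A$. The one on $A^\sharp$ follows,
because $R^3\delta\to0$.
\end{proof}

We shall use the interior Schauder estimate for kinetic equations (see
\cite{DP,IM}), in the following time-reversed form.

\begin{theo}\label{theo:schauder}
Let $\varphi$ be a classical solution of
$(\partial_s+v\cdot\nabla_x+A:\nabla^2_v+B\cdot\nabla_v)\varphi=0$ in
$Q=[0,1]\times\{|x|\leq1\}\times\{|v|\leq1\}$. Assume that $I/2\leq A\leq2I$,
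$|B|\leq1$, and that $A,B$ are $1$-Lipschitz. Then, for an absolute constant $C$,
$$|\nabla_v\varphi(0,0)|+|\nabla^2_v\varphi(0,0)|+
\sup_{0<|z|\leq1/8}\frac{|\varphi(0,z)-\varphi(0,0)|}{|z|^{1/3}}\leq C\sup_Q|\varphi| .$$
\end{theo}

Let $P_{s,t}$ be the transition operators of the diffusion with generator $L$.
We identify functions on $\cZ$ with functions on $\RR^6$ that are periodic in
$x$. For $u>0$ put
$$S_u(x,v)=(x+uv,v),\qquad O_u=\{|x|\leq Ru^{3/2},\ |v|\leq Ru^{1/2}\}\subset\RR^6,$$
$$\Pi_u\psi(z)=\frac1{|2O_u|}\int_{2O_u}\psi(S_uz+y)\,dy .$$

\begin{lem}\label{lem:kernel}
Let $0\leq s<t\leq T$, $u=t-s$ and $\psi\in C_b^\infty(\cZ)$.
\begin{itemize}
\item[a)] $\|P_{s,t}\psi\|_{C^3}\leq C\|\psi\|_{C^3}$ and
$\|P_{s,t}\psi\|_{L^1}\leq C\|\psi\|_{L^1}$.
\item[b)] For $j=1,2$ we have
$|\nabla^j_vP_{s,t}\psi|\lesssim u^{-j/2}\big(\Pi_u|\psi|+N^{-100}\|\psi\|_\infty\big)$.
\item[c)] If $\psi\geq0$, then
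$\displaystyle\Pi_u\psi\leq\frac C{|3O_u|}\int_{3O_u}P_{s,t}[\psi(\cdot+y)]\,dy$.
\end{itemize}
\end{lem}

\begin{proof}
For fixed $N$, the derivatives in $z$ of $(A^\sharp)^{1/2}$ and $B^\sharp$ are
all bounded. So $\varphi_s=P_{s,t}\psi$ belongs to $C^\infty_b$ and solves
$(\partial_s+L)\varphi=0$.

\smallskip
{\it a)} We use Oleinik's argument \cite[Section 3.2]{SV}. Let
$U=\sum_{|\gamma|\leq3}|\partial^\gamma\varphi|^2$. For $|\gamma|\leq3$,
$$(\partial_s+L)\partial^\gamma\varphi
=-\sum_l\gamma_l\,\partial_lA^\sharp:\nabla_v^2\partial^{\gamma-e_l}\varphi+O(U^{1/2}).$$
Since $A^\sharp\geq0$ has bounded second derivatives,
$(\partial_lA^\sharp:J)^2\leq C\,\mathrm{tr}(JA^\sharp J)$ for every symmetric
matrix $J$ \cite[Lemma 3.2.3]{SV}. The square of the above sum is therefore at
most $C\sum_{|\gamma'|\leq3}\nabla_v\partial^{\gamma'}\varphi\cdot
A^\sharp\nabla_v\partial^{\gamma'}\varphi$. It follows that
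$(\partial_s+L)U\geq-CU$, and the maximum principle gives the first bound. The
second one holds, on $\cZ$ as well as on $\RR^6$, because $|L^*1|\leq C$.

\smallskip
{\it c)} Let $Y^{s',z'}$ be the diffusion on $\RR^6$ started from $z'$ at time
$s'\in[s,t]$. Its velocity has bounded drift and diffusion coefficients. By the
exponential martingale inequality,
\begin{equation}\label{eq:tail}
\PP\big(Y^{s',z'}_t-S_{t-s'}z'\notin O_u\big)\leq Ce^{-cR^2}\leq N^{-100}.
\end{equation}
Thus $S_uz+2O_u\subset Y_t^{s,z}+3O_u$ with probability at least $1/2$, which
proves {\it c)}.

\smallskip
{\it b)} Fix $z=(x,v)$, and let $\sigma=R^{-5}\sqrt u$ and
$H=A^\sharp(s,z)^{1/2}$. Compose $\varphi$ with the map
$$(s',x',v')\in Q\ \mapsto\ \big(s+\sigma^2s',\ x+\sigma^2s'v+\sigma^3Hx',\ v+\sigma Hv'\big),$$
and call $Q'$ its image. The composed function solves a kinetic equation with
coefficients $H^{-1}A^\sharp H^{-1}$ and $\sigma H^{-1}B^\sharp$. If $|v|\geq3R$,
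these are $I$ and $0$. Otherwise, they are within $CR^{-2}$ of $I$ and $0$ in
Lipschitz norm. Theorem \ref{theo:schauder} therefore applies, and gives
\begin{equation}\label{eq:grad}
|\nabla_v^j\varphi_s(z)|\lesssim u^{-j/2}\sup_{Q'}|\varphi| .
\end{equation}

Take for a moment $\psi\in C_c^\infty(\RR^6)$, and let
$k(u)=\|P_{t-u,t}\psi\|_\infty$. This function is nonincreasing, so
$\sup_{Q'}|\varphi|\leq k(u/2)$. We average the H\"older estimate of Theorem
\ref{theo:schauder} over $|z'|\leq\lambda$ and use the $L^1$ bound in {\it a)}:
$$k(u)\leq C\lambda^{1/3}k(u/2)+C\lambda^{-6}R^{9}\sigma^{-12}\|\psi\|_{L^1}.$$
Fix $\lambda\leq 1/8$ with $C\lambda^{1/3}\leq2^{-7}$, multiply by $u^6$ and take
the supremum over $u$. We get $k(u)\lesssim u^{-6}\|\psi\|_{L^1}$. In other
words, the transition density on $\RR^6$ is $\lesssim u^{-6}$.

Return to a periodic $\psi$. For $(s',z')\in Q'$ we have $t-s'\geq u/2$ and
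$S_{t-s'}z'-S_uz\in O_u$. The density bound and \eqref{eq:tail} then give
$|\varphi_{s'}(z')|\lesssim\Pi_u|\psi|(z)+N^{-100}\|\psi\|_\infty$. We conclude
by \eqref{eq:grad}.
\end{proof}

The last tool is a version of the averaging lemma of \cite{GLPS}. Its proof along
free trajectories is in the manner of Bouchut and Desvillettes \cite{BD}.

\begin{lem}\label{lem:aver}
Let $k_\ell=\chi_\ell-\chi_{2\ell}$, and let $\psi$ be a bounded function
supported in $\{|v|\leq2R\}$. Define
$$\mathcal{T}g(u,x)=\int k_\ell(x-x'-uv')\,\psi(v')\,g(x',v')\,dx'dv' .$$
Then $\|\mathcal{T}g\|_{L^p(\RR\times\TT)}\lesssim
\ell^{1/p}\|\psi\|_\infty\|g\|_{L^p(\cZ_{2R})}$.
\end{lem}

\begin{proof}
The case $p=\infty$ is clear. By the Riesz--Thorin theorem it remains to treat
$p=2$. The Fourier coefficient of $\mathcal Tg(u,\cdot)$ at $\xi\in\mathbb Z^3$
is
$$\hat k_\ell(\xi)\int e^{-2i\pi u\,\xi\cdot v}\psi(v)\,\hat g(\xi,v)\,dv,$$
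and it vanishes for $\xi=0$. For $\xi\neq0$ we use Plancherel's identity in the
direction of $\xi$, and the Cauchy--Schwarz inequality in the orthogonal plane.
The integral in $u$ of the squared modulus is then at most
$$CR^2\,|\xi|^{-1}|\hat k_\ell(\xi)|^2\,\|\psi\|^2_\infty\int_{|v|\leq2R}|\hat g(\xi,v)|^2dv .$$
Since $|\hat k_\ell(\xi)|\leq C\min(1,\ell|\xi|)$, we have
$|\xi|^{-1}|\hat k_\ell(\xi)|^2\leq C\ell$. It remains to sum over $\xi$.
\end{proof}

\section{Absence of clusters in the stopped particle system}

Let
$$\nu_t=\mu_t-f_t,\qquad \Delta_t=\big(A[\nu_t],B[\nu_t]\big),$$
$$\tau=\inf\Big\{t\in[0,T]:\ \max_i|V^i_t|\geq R\ \mbox{ or }\
\sup_{\cZ_{2R}}|\Delta_t|\geq\delta^{1/2}\Big\},\qquad\inf\emptyset=\infty .$$
After time $\tau$, we let the particles move as independent diffusions with
generator $L$. In Sections 3 to 5, the symbols $Z^i,\mu,\nu,\Delta$ refer to this
modified system. It coincides with \eqref{eq:particles} on $\{\tau=\infty\}$, and
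we shall see that this event has probability close to $1$. Put
$$\cD_t\varphi=\1_{t<\tau}\big(A[\nu_t]:\nabla^2_v\varphi+B[\nu_t]\cdot\nabla_v\varphi\big),
\qquad\cE_t=\1_{t<\tau}|\Delta_t| .$$
Since $a_r(0)=0$, the diffusion matrix of $V^i$ before $\tau$ is
$2A[\mu_t](Z^i_t)$, and $A[\mu_t]=A^\sharp+A[\nu_t]$ on $\cZ_R$. The same holds
for the drift. For a regular deterministic test function, It\^o's formula and
Lemma \ref{lem:coef} give
\begin{equation}\label{eq:ito}
d\br{\nu_s,\varphi_s}=\Big(\br{\nu_s,(\partial_s+L)\varphi_s}
+\br{\mu_s,\cD_s\varphi_s}-\br{e_s,\varphi_s}\Big)ds+dM^\varphi_s ,
\end{equation}
where $M^\varphi$ is a continuous martingale with $M^\varphi_0=0$ and
\begin{equation}\label{eq:bracket}
d\br{M^\varphi}_s\leq\frac CN\br{\mu_s,|\nabla_v\varphi_s|^2}\,ds .
\end{equation}
Indeed, the diffusion matrix of each particle is bounded by $C$. In the
conservative case we also use
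$(\xi_i-\xi_j)\cdot a_r(\xi_i-\xi_j)\leq2\xi_i\cdot a_r\xi_i+2\xi_j\cdot a_r\xi_j$.
The choice of the noises plays no other role before Section 6.

\smallskip

We observe $\nu_t$ at a resolution slightly finer than $(\eps,r)$. Take an even
smooth function on $\RR^6$, compactly supported in the open unit ball, with
integral $1$ and vanishing moments of orders $1,\dots,\lceil110/\eta\rceil$. Take
also an even smooth majorant of its absolute value, supported in the same ball.
Rescale both to the widths $\eps/R$ in $x$ and $r/R$ in $v$, preserving their
integrals, and call the results $\zeta$ and $\zeta^+$. Both have supremum
$\lesssim N\delta^2$ and $C^3$ norm $\lesssim N^2$. We write
$\zeta_z=\zeta(z-\cdot)$, $\zeta^+_z=\zeta^+(z-\cdot)$ and
$$g_t(z)=\zeta*\nu_t(z)=\br{\nu_t,\zeta_z}.$$
When all particles lie in $\cZ_R$, we have $g_t=-\zeta*f_t$ outside $\cZ_{2R}$.
This is $O(N^{-100}\br v^{-4})$, and will always contribute negligibly.

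Say that a function $\Psi$ is {\it resolved} if
$|\nabla_x^j\nabla_v^k\Psi|\leq C_{j,k}N^{10}\eps^{-j}r^{-k}$ for all $j,k$. By
Taylor's formula,
\begin{equation}\label{eq:resolved}
\|\Psi-\zeta*\Psi\|_\infty+\Big|\br{\nu_t,\Psi}-\int g_t\Psi\,dz\Big|\leq CN^{-100}
\qquad\mbox{for resolved }\Psi .
\end{equation}
The kernels defining $A[\cdot]$ and $B[\cdot]$ are resolved, and so is
$\Delta_t$.

\begin{prop}\label{prop:density}
For every $n\geq2$, uniformly in $z\in\cZ$ and $0\leq s\leq T$,
$0<u\leq T-s$,
\begin{equation}\label{eq:density}
\|\br{\mu_s,\zeta^+_z}\|_n\leq C,\qquad\|\br{\mu_s,\Pi_u\zeta_z^+}\|_n\leq C .
\end{equation}
Moreover, there are random variables $\Xi_{t,z}$ with
$\|\Xi_{t,z}\|_n\lesssim\delta$ such that
\begin{equation}\label{eq:duhamel}
|g_t(z)|\lesssim\Xi_{t,z}+\int_{N^{-20}\leq u\leq t}
\br{\mu_{t-u},\cE_{t-u}\,\Pi_u\zeta_z^+}\,\frac{du}u .
\end{equation}
\end{prop}

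\begin{proof}
Let $\Gamma_n$ be the supremum of $\|\br{\mu_s,P_{s,t}\zeta^+_z}\|_n$ over
$s\leq t\leq T$ and $z\in\cZ$. It is finite. Translates of $\zeta_z^+$ are of the
same form, so Lemma \ref{lem:kernel} {\it c)} gives
\begin{equation}\label{eq:Gamma}
\|\br{\mu_s,\Pi_u\zeta_z^+}\|_n\leq C\Gamma_n .
\end{equation}
Apply \eqref{eq:ito} on $[0,s]$ to $\varphi_{s'}=P_{s',t}\psi$, where $\psi$ is
$\zeta_z$ or $\zeta^+_z$. The term with $\partial_s+L$ vanishes. We have
$\|\varphi_{s'}\|_{L^1}\leq C$ and $\|\varphi_{s'}\|_\infty\lesssim N\delta^2$.
Hence the term with $e$ is $O(\delta)$, and Bernstein's inequality for
independent variables gives $\|\br{\nu_0,\varphi_0}\|_n\lesssim\delta$.

In the two other terms, the times $s'>t-N^{-20}$ contribute negligibly to the
drift and to the bracket, by Lemma \ref{lem:kernel} {\it a)}. At earlier times we
use Lemma \ref{lem:kernel} {\it b)}. With $u=t-s'$, and up to negligible terms,
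$$|\cD_{s'}\varphi_{s'}|\lesssim u^{-1}\cE_{s'}\,\Pi_u\zeta_z^+,\qquad
\frac1N|\nabla_v\varphi_{s'}|^2\lesssim u^{-1}\delta^2\,\Pi_u\zeta^+_z .$$
By \eqref{eq:bracket}, \eqref{eq:Gamma} and the Burkholder--Davis--Gundy
inequality, $\|M_s^\varphi\|_n\lesssim\delta(1+\Gamma_n)^{1/2}$. Altogether,
\begin{equation}\label{eq:duh2}
|\br{\nu_s,P_{s,t}\psi}|\lesssim\Xi+\int_{N^{-20}\leq u\leq t}
\br{\mu_{t-u},\cE_{t-u}\,\Pi_u\zeta_z^+}\,\frac{du}u,
\qquad\|\Xi\|_n\lesssim\delta(1+\Gamma_n)^{1/2}.
\end{equation}
Take $\psi=\zeta_z^+$. We have $\br{f_s,P_{s,t}\psi}\leq C$, and
$\cE\leq\delta^{1/2}$ at the positions of the particles. So \eqref{eq:Gamma} and
\eqref{eq:duh2} yield
$$\Gamma_n\leq C+CR^{C_0}\delta^{1/2}(1+\Gamma_n).$$
For $\eta<\alpha/(2C_0)$ this implies $\Gamma_n\leq C$, which proves
\eqref{eq:density}. Then \eqref{eq:duh2} with $\psi=\zeta_z$ and $s=t$ is
\eqref{eq:duhamel}.
\end{proof}

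The field $\cE_s$ depends on the particles at which it is evaluated. The density
bound allows us to ignore this dependence in $L^p$.

\begin{lem}\label{lem:schur}
Let $(\Theta_y)$ be deterministic nonnegative functions on $\cZ$, indexed by a
measure space of total mass $\lesssim1$. Assume that
$\sup_z\int\Theta_y(z)\,dy\leq C$, and that
$\sup_y\|\br{\mu_s,\Theta_y}\|_n\leq C_nR^3$ for every $n$. Then
$$\|\br{\mu_s,\cE_s\Theta_y}\|_{L^p(\PP\otimes dy)}\lesssim
\|\cE_s\|_{L^p(\Omega\times\cZ_{2R})}+N^{-10}.$$
\end{lem}

\begin{proof}
By H\"older's inequality,
$\br{\mu_s,\cE_s\Theta_y}^p\leq\br{\mu_s,\Theta_y}^{p-1}\br{\mu_s,\cE_s^p\Theta_y}$.
For each $y$, the event $\br{\mu_s,\Theta_y}>R^4$ has probability smaller than any
power of $N$. As $\cE_s\leq1$ on $\cZ_{2R}$, the same is true of its contribution
to the expectation. Integrating in $y$, we get
$$\EE\int\br{\mu_s,\cE_s\Theta_y}^p\,dy\leq CR^{4p}\,\EE\br{\mu_s,\cE_s^p}+CN^{-20p}.$$
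Next, \eqref{eq:resolved} and Jensen's inequality give
$\cE_s^p\leq C\zeta^+*\cE_s^p+CN^{-100p}$. For $s<\tau$ the particles lie in
$\cZ_R$, so
$$\br{\mu_s,\cE_s^p}\leq C\int_{\cZ_{2R}}\br{\mu_s,\zeta_z^+}\,\cE_s(z)^p\,dz+CN^{-100p}.$$
For each $z$ we discard the event $\br{\mu_s,\zeta_z^+}>R$ in the same way, using
\eqref{eq:density}.
\end{proof}

\section{Fluctuations of the empirical measure}

For a random field $F$ define
$$\tn F^p=\EE\int_0^T\1_{t<\tau}\int_{\cZ_{2R}}|F_t(z)|^p\,dz\,dt .$$
The quantity to be estimated is
$$\cX=\tn\Delta+\delta ,$$
which is finite by the definition of $\tau$. We first consider the finest scale.

\begin{prop}\label{prop:micro}
We have $\tn g\lesssim\cX$ and $\|g_0\|_{L^p(\Omega\times\cZ_{2R})}\lesssim\delta$.
\end{prop}

\begin{proof}
For fixed $u$, the family $\Theta_z=\Pi_u\zeta_z^+$, $z\in\cZ_{2R}$, satisfies
the hypotheses of Lemma \ref{lem:schur}. This follows from \eqref{eq:density} and
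from $\int_\cZ\Pi_u\zeta^+_z(z')\,dz=\int\zeta^+$. We take the norm of
\eqref{eq:duhamel} and use Minkowski's inequality in $u$, which costs a factor
$C\log N$. The second bound is \eqref{eq:duhamel} at $t=0$.
\end{proof}

On smooth observables the dependence on $\cX$ is much weaker. We use duality with
the linearized equation, whose nonlocal part loses no derivative. For a recent
use of the adjoint linearized equation in the uniqueness theory of
\eqref{eq:VPL}, see Wang \cite{Wan}.

\begin{prop}\label{prop:macro}
For $t\leq T$ and deterministic $\psi\in C^\infty_b(\cZ)$,
$$\|\br{\nu_t,\psi}\|_p\lesssim\|\psi\|_{C^3}\big(\delta+\delta^{1/2}\cX\big).$$
\end{prop}

\begin{proof}
Let $w(t)$ be the supremum of the left hand side over $\|\psi\|_{C^3}\leq1$. For
such a $\psi$, apply \eqref{eq:ito} to $\varphi_s=P_{s,t}\psi$, which satisfies
$\|\varphi_s\|_{C^3}\leq C$. The initial term, the martingale and the term with
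$e$ are $O(\delta)$ in $L^p(\Omega)$. We split the remaining term as
$$\br{\mu_s,\cD_s\varphi_s}=\br{f_s,\cD_s\varphi_s}+\br{\nu_s,\cD_s\varphi_s}.$$

Let $c_r=\nabla\cdot b_r=-2r^{-1}|w|^{-2}\omega'(|w|/r)$, so that
$\|c_r\|_{L^1}=8\pi$. Integrating by parts in $v$, we find
$\br{f_s,\cD_s\varphi_s}=\1_{s<\tau}\br{\nu_s,\psi_s}$, where
$$\psi_s=\sum_{k,l}\big(\chi_\eps\otimes a_r^{kl}\big)*\big(\varphi_s\,\partial_{v_kv_l}f_s\big)
-(\chi_\eps\otimes c_r)*(\varphi_sf_s)
+q\sum_kK^k*\chi_\eps*\int\varphi_s\,\partial_{v_k}f_s\,dv .$$
This function is deterministic and smooth, and $\|\psi_s\|_{C^3}\leq C$ by (H).
Hence $\|\br{f_s,\cD_s\varphi_s}\|_p\leq Cw(s)$. It is essential that no power of
$R$ appears here.

For the other part, write
$$|\br{\nu_s,\cD_s\varphi_s}|\leq\int|g_s|\,|\cD_s\varphi_s|\,dz
+\br{\mu_s+f_s,|\cD_s\varphi_s-\zeta*\cD_s\varphi_s|} .$$
We have $\cE_s\leq\delta^{1/2}$ on $\cZ_{2R}$, the function $\Delta_s$ is
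resolved, and $\nabla_v\varphi_s,\nabla_v^2\varphi_s$ are Lipschitz. Therefore,
on $\cZ_R$,
$$|\cD_s\varphi_s-\zeta*\cD_s\varphi_s|\leq C\delta^{1/2}(\eps+r)+CN^{-100}\leq C\delta .$$
Larger velocities involve only the tail of $f$, and $|\Delta_s|\leq CN$
everywhere. So
$$|\br{\nu_s,\cD_s\varphi_s}|\leq C\delta^{1/2}\1_{s<\tau}\|g_s\|_{L^1(\cZ_{2R})}+C\delta .$$
We have obtained
$w(t)\leq C\int_0^tw(s)\,ds+C\delta+CR^3\delta^{1/2}\tn g$. Gronwall's lemma and
Proposition \ref{prop:micro} finish the proof.
\end{proof}

\section{Contraction estimate for the empirical coefficients}

\begin{prop}\label{prop:close}
There is a number $C_1(p)$, depending only on $p$, such that
$\cX+\tn g\leq CR^{C_1(p)}\delta$ if $\eta$ is small enough.
\end{prop}

\begin{proof}
We introduce three parameters $\varrho,\Lambda,\ell_0$ satisfying
\begin{equation}\label{eq:param}
2r\leq\varrho\leq1,\qquad\varrho^{-1}\leq\Lambda\leq r^{-1},\qquad
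\ell_0\in\{2^j\eps:j\geq1\},\qquad\Lambda\ell_0\leq1/10 .
\end{equation}
The implicit constants in parts {\it a)} to {\it c)} do not depend on them. Let
$h$ be an entry of $a_r$ or $b_r$, or the constant $1$, and let
$\Delta^h_t=(\chi_\eps\otimes h)*\nu_t$. Since $K\in L^1(\TT)$, we have
$\tn\Delta\leq C\sum_h\tn{\Delta^h}$. We fix $h$ and split it as $h=h^<+h^>$,
with $h^>(w)=\omega(|w|/\varrho)h(w)$.

\medskip
{\it a) Small relative velocities.} The kernel $\chi_\eps\otimes h^<$ is
resolved, and its $L^1$ norm is at most $C\varrho$. By \eqref{eq:resolved},
Young's inequality and Proposition \ref{prop:micro},
\begin{equation}\label{eq:near}
\tn{(\chi_\eps\otimes h^<)*\nu}\lesssim\varrho\,\cX .
\end{equation}

For the rest of the kernel, fix $v$ with $|v|\leq2R$ and put
$\psi(v')=h^>(v-v')(1-\omega_R(v'))$. This function is supported in
$\{|v'|\leq2R\}$, and $|\nabla^k\psi|\leq C_k\varrho^{-2-k}$. For $t<\tau$, up to
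a negligible term,
\begin{equation}\label{eq:tele}
(\chi_\eps\otimes h^>)*\nu_t(x,v)=\br{\nu_t,\chi_{\ell_0}(x-\cdot)\otimes\psi}
+\sum_\ell U_\ell(t,x),
\end{equation}
where $U_\ell(t,x)=\br{\nu_t,k_\ell(x-\cdot)\otimes\psi}$ and $\ell$ runs over
the $O(\log N)$ scales $\eps,2\eps,\dots,\ell_0/2$. All bounds below are uniform
in $v$.

\medskip
{\it b) Large spatial scales.} By Proposition \ref{prop:macro}, for every
$(t,x)$,
\begin{equation}\label{eq:low}
\|\br{\nu_t,\chi_{\ell_0}(x-\cdot)\otimes\psi}\|_p
\lesssim\varrho^{-5}\ell_0^{-6}\big(\delta+\delta^{1/2}\cX\big).
\end{equation}

\medskip
{\it c) Small spatial scales.} We claim that
\begin{equation}\label{eq:high}
\|\1_{t<\tau}U_\ell\|_{L^p(\Omega\times[0,T]\times\TT)}
\lesssim\varrho^{-2}\big(\Lambda^{-1/p}+\Lambda^3\ell_0\big)\cX+\varrho^{-2}\Lambda\,\delta .
\end{equation}
Let $\theta=\Lambda\ell$ and
$I(s)=\EE\big(\1_{s<\tau}\|g_s\|^p_{L^p(\cZ_{2R})}\big)$. Put $s_0=0$. In each
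interval $[(k-1)\theta/2,k\theta/2]$ contained in $[0,T]$, choose a time $s_k$ at
which $I$ does not exceed its mean value over the interval. These deterministic
times cut $[0,T]$ into blocks of length at most $\theta$, and
\begin{equation}\label{eq:grid}
\sum_kI(s_k)\leq I(0)+\frac2\theta\tn g^p .
\end{equation}
For $0\leq u\leq\theta$ define
$$\Phi^x_u(z')=k_\ell(x-x'-uv')\,\psi(v'),\qquad
\Theta^x_u(z')=\ell^{-3}\,\1_{\{|x-x'-uv'|\leq2\ell,\ |v'|\leq2R\}} .$$
Then $|\nabla_v^j\Phi^x_u|\leq C\varrho^{-2}\Lambda^j\Theta_u^x$ for $j\leq2$.
Let $L_v=A^\sharp:\nabla_v^2+B^\sharp\cdot\nabla_v$. The functions $\Phi^x_u$ and
$L_v\Phi_u^x$ are resolved. This follows from \eqref{eq:param} and from the
bounds $C_{j,k}\eps^{-j}r^{-k}$ on the derivatives $\nabla_x^j\nabla_v^k$ of
$A^\sharp$ and $B^\sharp$.

The function $s\mapsto\Phi^x_{t-s}$ solves the free transport equation. If $t$
lies in the block starting at $s_k$, then \eqref{eq:ito} and \eqref{eq:resolved}
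give, up to a negligible term,
\begin{align*}
U_\ell(t,x)={}&\mathcal Tg_{s_k}(t-s_k,x)
+\int_{s_k}^t\!\int g_s\,L_v\Phi^x_{t-s}\,dz'ds
+\int_{s_k}^t\br{\mu_s,\cD_s\Phi^x_{t-s}}\,ds\\
&-\int_{s_k}^t\br{e_s,\Phi^x_{t-s}}\,ds+\big(M^\Phi_t-M^\Phi_{s_k}\big).
\end{align*}
We multiply by $\1_{t<\tau}$, which is at most $\1_{s<\tau}$ for $s\leq t$, and
estimate the five terms in $L^p(\Omega\times[0,T]\times\TT)$.

For the first term we apply Lemma \ref{lem:aver} in each block. By
\eqref{eq:grid} and Proposition \ref{prop:micro}, its norm is
$$\lesssim\varrho^{-2}\Big(\ell\sum_kI(s_k)\Big)^{1/p}
\lesssim\varrho^{-2}\big(\delta+\Lambda^{-1/p}\cX\big).$$

The kernel $\Theta^x_u(z')$ has integral at most $C$ in $x$, and at most $CR^3$
in $z'$. By Schur's test, the norm of the second term is
$\lesssim\varrho^{-2}\Lambda^2\theta\,\tn g\lesssim\varrho^{-2}\Lambda^3\ell_0\cX$.

For the third term, define $\tilde\Theta^x_u$ like $\Theta^x_u$, with $4\ell$ and
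$3R$ in place of $2\ell$ and $2R$. Since $\eps\leq\ell$ and $ur\leq\ell$, we have
$\Theta^x_u\leq\int\tilde\Theta_u^x(z)\,\zeta_z^+\,dz$. Hence
$\|\br{\mu_s,\Theta_u^x}\|_n\leq C_nR^3$ by \eqref{eq:density}. Lemma
\ref{lem:schur} thus applies to the family $(\Theta^x_u)_{x\in\TT}$. With
Minkowski's inequality in $u$, it shows that this term too has norm
$\lesssim\varrho^{-2}\Lambda^3\ell_0\cX$.

The fourth term is at most $C\varrho^{-2}\delta$. Finally, by \eqref{eq:bracket},
the bracket of the martingale is at most
$$\frac{C\varrho^{-4}\Lambda^2}{N\ell^3}\int_{s_k}^t\br{\mu_s,\Theta^x_{t-s}}\,ds .$$
As $(N\ell^3)^{-1}\leq\delta^2$, the fifth term has norm
$\lesssim\varrho^{-2}\Lambda\delta$. This proves \eqref{eq:high}.

\medskip
{\it d) Conclusion.} By \eqref{eq:near}--\eqref{eq:high}, there is an absolute
constant $C_0$ such that
$$\cX\leq CR^{C_0}\Big(\varrho+\varrho^{-2}\Lambda^{-1/p}+\varrho^{-2}\Lambda^3\ell_0
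+\varrho^{-5}\ell_0^{-6}\delta^{1/2}\Big)\cX
+CR^{C_0}\big(\varrho^{-2}\Lambda+\varrho^{-5}\ell_0^{-6}\big)\delta .$$
Choose
$$\varrho=R^{-C_0-1},\qquad\Lambda=\varrho^{-3p},\qquad
\tfrac12\varrho^3\Lambda^{-3}<\ell_0\leq\varrho^3\Lambda^{-3}.$$
Up to a factor $2$, these are powers of $R=N^\eta$ whose exponents depend only on
$p$. On the other hand $\eps,r,\delta^{1/2}\leq N^{-\alpha/2}$. So for small
$\eta$ the conditions \eqref{eq:param} can be met, and
$\varrho^{-5}\ell_0^{-6}\delta^{1/2}\leq\varrho$. The factor in front of $\cX$ on
the right is then at most $4C/R\leq1/2$. This gives the bound on $\cX$, and
Proposition \ref{prop:micro} gives the one on $\tn g$.
\end{proof}

The exponent $p$ is still free, and we now use it to remove the stopping time.

\begin{proof}[\bf Proof of Theorem \ref{theo:local}]
We may assume that $\kappa<\alpha/2$. Choose $p\geq2$ with $\kappa p/2\geq D+37$.
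Then choose $\eta\leq\kappa/10$ so small that Proposition \ref{prop:close} holds
and $\eta\,p\,C_1(p)\leq1$. Decreasing $\eta$ if necessary, we have
\begin{equation}\label{eq:Lp}
\tn g^p+\EE\|g_0\|^p_{L^p(\cZ_{2R})}\leq CN\delta^p .
\end{equation}
In the modified system, the velocities have drift and diffusion coefficients
bounded by $C$, and their initial values have all moments. By Kolmogorov's
criterion and Markov's inequality, the event
$$\Omega_0=\Big\{|V^i_t|<R\mbox{ and }|Z^i_t-Z^i_s|\leq N|t-s|^{1/3}
\mbox{ for all }i\mbox{ and all }s,t\leq T\Big\}$$
has probability at least $1-CN^{-D}$. On $\Omega_0$,
$$|g_t(z)-g_s(z')|\leq N^4\big(|t-s|^{1/3}+|z-z'|\big).$$

Suppose that $\Omega_0$ holds and that $|g_t(z)|>N^{\kappa/2}\delta$ for some
$t\leq\tau\wedge T$ and $z\in\cZ_{2R}$. Then
$|g_s(z')|\geq N^{\kappa/2}\delta/2$ whenever $|t-s|\leq N^{-18}$ and
$|z-z'|\leq N^{-6}$. Distinguishing the cases $t\geq N^{-18}$ and $t<N^{-18}$, we
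see that
$$\int_0^{\tau\wedge T}\!\!\int_{\cZ_{2R}}|g_s|^p\,dz\,ds+\int_{\cZ_{2R}}|g_0|^p\,dz
\geq cN^{-36}N^{\kappa p/2}\delta^p .$$
By \eqref{eq:Lp}, this has probability at most $CN^{-D}$.

Hence, with probability at least $1-CN^{-D}$, the event $\Omega_0$ holds and
$|g|\leq N^{\kappa/2}\delta$ on $[0,\tau\wedge T]\times\cZ_{2R}$. In that case
\eqref{eq:resolved} gives, for all $t\leq\tau\wedge T$,
$$\sup_\cZ\Big(|\Delta_t|+|(\chi_\eps\otimes\chi_r)*\nu_t|\Big)
\leq CR^3N^{\kappa/2}\delta=o(N^\kappa\delta).$$
Since $N^\kappa\delta\leq\delta^{1/2}$, neither condition in the definition of
$\tau$ holds at time $\tau\wedge T$. By continuity $\tau=\infty$, so the modified
system is the original one. It remains to add the biases $A[f]-\bar A$,
$B[f]-\bar B$ and $(\chi_\eps\otimes\chi_r)*f-f$, which are $O(\delta)$.
\end{proof}

\section{Coupling with nonlinear processes and explicit rates}

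We return to the system \eqref{eq:particles}. As in Fournier \cite{Fou}, we
compare square roots of diffusion matrices. In the conservative case, we must
also remove the correlations between the noises acting on different particles.

\begin{proof}[\bf Proof of Theorem \ref{main}]
{\it a) Construction.} Let $M=(M^1,\dots,M^N)$ be the martingale part of
$(V^1,\dots,V^N)$, and let $\Sigma_t\,dt$ be its bracket. The $3\times3$ blocks of
$\Sigma$ are $\Sigma^{ii}=2A[\mu](Z^i)$ and, for $i\neq j$,
$$\Sigma^{ij}=0\qquad\mbox{or}\qquad
\Sigma^{ij}=-\frac2N\chi_\eps(X^i-X^j)\,a_r(V^i-V^j),$$
according to the choice of the noises. Let $H_t$ be the block diagonal matrix
with blocks $(2\bar A(t,Z^i_t))^{1/2}$. It is invertible by Lemma \ref{lem:coef}.
Put $J=H^{-1}\Sigma H^{-1}$. By the representation theorem for continuous
martingales, an extension of the filtered probability space carries a standard
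Brownian motion $W=(W^1,\dots,W^N)$ in $\RR^{3N}$ such that
$$dM=HJ^{1/2}dW .$$

The matrix $\bar A$ is nonnegative with bounded second derivatives, so
$\bar A^{1/2}$ is Lipschitz in $z$ \cite[Theorem 5.2.3]{SV}. So is $\bar B$. Let
$\bar Z^i$ be the strong solution of \eqref{eq:nonlin} with these coefficients,
driven by $W^i$ and started from $Z^i_0$. These processes are independent and
identically distributed.

\medskip
{\it b) Estimate.} Let $\kappa<\alpha$. Let $\tau'$ be the first time at which,
for some $i$,
$$|V^i|\geq N^\kappa\qquad\mbox{or}\qquad
\big(|A[\mu]-\bar A|+|B[\mu]-\bar B|\big)(Z^i)\geq N^\kappa\delta .$$
By Theorem \ref{theo:local}, $\PP(\tau'\leq T)\leq CN^{-D}$. Before $\tau'$, the
operator norm of $H^{-1}$ is at most $CN^{3\kappa/2}$, and
$$\sum_{j\neq i}|\Sigma^{ij}|^2\leq\frac C{N\eps^3r}\,\mathrm{tr}\,A[\mu](Z^i)\leq C\delta^2 .$$
Each row of $J-I=H^{-1}(\Sigma-H^2)H^{-1}$ therefore has Euclidean norm at most
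$CN^{4\kappa}\delta$. By the spectral theorem, $(J^{1/2}-I)^2\leq(J-I)^2$.
Comparing diagonal entries, we get the same bound for the rows of $J^{1/2}-I$.
Now
$$dV^i=\bar B(t,Z^i)\,dt+\big(2\bar A(t,Z^i)\big)^{1/2}dW^i
+(B[\mu]-\bar B)(Z^i)\,dt+\big[H(J^{1/2}-I)\,dW\big]^i .$$
The Burkholder--Davis--Gundy inequality and Gronwall's lemma give, for every $n$,
$$\Big\|\sup_{t\leq\tau'\wedge T}|Z^i_t-\bar Z_t^i|\Big\|_n\leq C_nN^{4\kappa}\delta .$$
Markov's inequality with $n$ large and a union bound over $i$ prove the first
assertion with $5\kappa$ in place of $\kappa$, which is enough. The second one
follows by the Cauchy--Schwarz inequality on the exceptional event. Indeed,
$A[\mu]$ and $B[\mu]$ are always bounded by $CN$, so that
$\|\max_i\sup_t|Z_t^i-\bar Z_t^i|\|_4\leq CN^2$.

\medskip
{\it c) Identification.} The law of $\bar Z^1_t$ does not depend on $N$. By
{\it b)} and the law of large numbers, it is the weak limit of $\mu_t$. By Theorem
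\ref{theo:local}, this limit is $f_t$. Hence the $\bar Z^i$ are indeed copies of
the nonlinear process.
\end{proof}

Let $P$ be the law of the nonlinear process on $C([0,T],\cZ)$. Let $\mathcal W_2$
be the Wasserstein distance between laws of $k$ paths, for the cost
$\sum_{i\leq k}\sup_t|z^i_t-\bar z^i_t|^2$. Balancing the last two terms of
$\delta$ gives the following statement.

\begin{coro}\label{coro:rate}
Assume (H). Let $0<\beta<1/3$, $\eps=N^{-\beta}$ and $r=N^{-(1-3\beta)/7}$. For
every $\kappa>0$ and every $k\leq N$,
$$\frac1k\,\mathcal W_2^2\big(\mathrm{law}(Z^1,\dots,Z^k),P^{\otimes k}\big)
\leq C\,N^{-4\min\left(\beta,\frac{1-3\beta}7\right)+\kappa}.$$
For $\beta=1/10$ the right hand side is $CN^{-2/5+\kappa}$.
\end{coro}

We end with the limits of these results. They hold on the time intervals where
\eqref{eq:VPL} has a regular solution without vacuum, and they say nothing about
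the length of these intervals. The vanishing truncation of the Coulomb kernel and
the smoothing of the Poisson force at scale $\eps$ are used in the proof, whereas
the homogeneous result of \cite{FW2} needs no truncation. Finally, when $N\eps^3$
stays bounded, the empirical coefficients do not converge at a fixed time. A
derivation of \eqref{eq:VPL} in that regime would have to average them along the
trajectories, which we have not done.

\end{document}
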